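\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{claim*}{Claim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\topo}{\operatorname{top}}
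\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{Measures of intermediate entropies for analytic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an ergodic measure of a real-analytic vector field, in any dimension, is a limit of ergodic measures of every smaller entropy, provided it has at most one zero Lyapunov exponent besides that of the flow direction. Thus Katok's intermediate entropy conjecture, which is false in class $C^\infty$, holds for all analytic diffeomorphisms away from homoclinic tangencies and for all analytic vector fields on four-manifolds. Moreover, for any number of zero exponents, we show that stable and unstable manifolds which are jointly integrable to infinite order along an ergodic measure are jointly integrable by analytic leaves.
\end{abstract}

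\section{Introduction}

By the variational principle, the topological entropy of a dynamical system is the supremum of the entropies of its ergodic measures. Which smaller values occur is a finer question. For smooth systems the basic result is due to Katok.

\begin{theorem*}[\cite{Kat,KM}]
Let $\mu$ be an ergodic measure of a $C^2$ diffeomorphism $f$, with positive entropy and without zero Lyapunov exponents. Then $f$ has horseshoes whose entropy is arbitrarily close to $h_\mu(f)$.
\end{theorem*}

A horseshoe carries ergodic measures of every entropy below its own. So a $C^2$ surface diffeomorphism has the {\it intermediate entropy property}: each number in $[0,h_{\topo}(f))$ is the entropy of an ergodic measure. Katok expected the same in every dimension.

\begin{conjecture*}
The intermediate entropy property holds for all sufficiently regular diffeomorphisms and flows on closed manifolds.
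\end{conjecture*}

Li, Shi, Wang and Wang \cite{LSWW} proved this for star vector fields, whose ergodic measures are all hyperbolic. When zero exponents occur, the known results use a global structure, such as a skew product with hyperbolic fibres \cite{Sun1}, a homogeneous space \cite{GSW}, or a partially hyperbolic splitting with minimal strong foliations \cite{YZ,DGRZ}.

Recently Lin and Tian \cite{LT} disproved the conjecture for $C^\infty$ diffeomorphisms in every dimension at least three. They take a smooth function that vanishes exactly on a subshift of a horseshoe, and use it to push the other orbits along a neutral direction. In dimension three their measure has just one zero exponent. So in class $C^\infty$ a single zero exponent destroys the conclusion that follows from Katok's theorem.

We show that this cannot happen in the real-analytic category. Throughout, $M$ is a closed real-analytic manifold and $X$ is a real-analytic vector field on $M$, with flow $\phi_t$. Singularities of any kind are allowed. For an ergodic measure $\mu$ of positive entropy, let $c(\mu)$ be the number of its zero Lyapunov exponents, not counting the one in the flow direction.

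\begin{theoremalph}\label{Thm:A}
Let $\mu$ be an ergodic measure of an analytic vector field $X$, with $h_\mu(X)>0$ and $c(\mu)\le 1$. Then for every $h\in[0,h_\mu(X)]$, the measure $\mu$ is a weak$^*$ limit of ergodic measures of entropy $h$.
\end{theoremalph}

No dominated splitting is assumed, and the dimension is arbitrary. By suspension the theorem applies to diffeomorphisms.

\begin{corollary*}
The following analytic systems have the intermediate entropy property:
\begin{enumerate}
\item diffeomorphisms, in any dimension, that are not $C^1$ limits of diffeomorphisms with a homoclinic tangency;
\item partially hyperbolic diffeomorphisms with one-dimensional center;
\item all vector fields on manifolds of dimension at most four.
\end{enumerate}
\end{corollary*}

Indeed, in each case $c(\mu)\le1$ for all ergodic measures of positive entropy. This is \cite[Proposition 3.4]{LVY} in the first case, it is clear in the second, and it follows from Ruelle's inequality in the third.

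With a zero exponent there is no shadowing lemma: gluing two typical orbits leaves an error in the center direction. There need not be any horseshoe either, as the product of an Anosov map and an irrational rotation shows. We prove that the gluing errors either can be corrected or are exactly zero.

The alternative is decided by the small quadrilaterals formed by the stable and unstable manifolds of typical points. We call $\mu$ {\it formally integrable} if they close up to infinite order, modulo the flow; see Definition \ref{Def:integrable}. In class $C^\infty$ this still allows flat errors that all have the same sign. The next theorem excludes them, for any number of zero exponents.

\begin{theoremalph}\label{Thm:B}
Let $\mu$ be a formally integrable ergodic measure of an analytic vector field $X$, with $h_\mu(X)>0$. Then almost every $x$ lies on a germ of analytic submanifold $L_x$, tangent to $X$, with $T_xL_x\subset E^u_x\oplus\RR X(x)\oplus E^s_x$, such that $L_y$ is the germ of $L_x$ at $y$ for almost all $y$ near $x$ in $W^s(x)$ and in $W^u(x)$. The entropies of the ergodic measures of $X$ contain a dense subset of $[0,h_\mu(X)]$.
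\end{theoremalph}

Here ``almost all $y$'' refers to the conditional measures of $\mu$. We do not settle the analytic conjecture in full. What remains is the case of measures with $c(\mu)\ge2$, where Theorem \ref{Thm:B} treats only the formally integrable ones and gives only a dense set of values.

Several ideas come from earlier work. Dichotomies between quantitative non-integrability and integrability to high order are due to Tsujii and Zhang \cite{TZ} and to Eskin, Potrie and Zhang \cite{EPZ}; see also \cite{BEFRH}. Our oscillatory estimate follows Dolgopyat's method \cite{Dol} in the form given by Dyatlov and Jin \cite{DJ}, which we adapt to arbitrary ergodic measures. The closest relative of Theorem \ref{Thm:B} that we know is a theorem of Gao and Shen \cite{GS}: over an analytic expanding circle map, an analytic function with a maximizing measure of positive entropy is cohomologous to a constant. The passage from approximate to exact values of entropy is a category argument as in \cite{Sun2}.

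\subsection{Proof of main theorems}

Call an ergodic measure $\mu$ of positive entropy {\it flexible} if the following holds for every $a\in(0,h_\mu(X))$, every $\varepsilon>0$ and every neighborhood $\cU$ of $\mu$. There is an ergodic measure $\nu\in\cU$ with $|h_\nu(X)-a|<\varepsilon$, which has at least as many positive exponents and at least as many negative exponents as $\mu$. The theorems rest on two propositions, proved in Sections \ref{Sec:integrable} and \ref{Sec:nonintegrable}.

\begin{proposition}\label{Prop:integrable}
If $\mu$ is formally integrable, then the germs $L_x$ of Theorem \ref{Thm:B} exist and $\mu$ is flexible.
\end{proposition}

\begin{proposition}\label{Prop:nonintegrable}
If $c(\mu)=1$ and $\mu$ is not formally integrable, then $\mu$ is flexible.
\end{proposition}

Theorem \ref{Thm:B} is contained in Proposition \ref{Prop:integrable}. A measure with $c(\mu)=0$ is trivially formally integrable.

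\begin{proof}[Proof of Theorem \ref{Thm:A}]
We may assume $h<h_\mu(X)$. In the space of invariant measures, the ergodic ones form an intersection of open sets $O_1,O_2,\dots$, and entropy is upper semi-continuous \cite{New}. Put $\mu_0=\mu$, and let $\cU_0$ be any closed neighborhood of $\mu$.

Suppose that $\cU_{l-1}$ is a closed neighborhood of an ergodic measure $\mu_{l-1}$, of entropy larger than $h$ and with $c(\mu_{l-1})\le1$. By the propositions $\mu_{l-1}$ is flexible. So the interior of $\cU_{l-1}$ contains an ergodic measure $\mu_l$ with $h<h_{\mu_l}(X)<h+1/l$ and $c(\mu_l)\le1$. Choose a closed neighborhood $\cU_l\subset\cU_{l-1}\cap O_l$ of $\mu_l$ on which entropy is smaller than $h+1/l$.

An accumulation point of $(\mu_l)$ lies in every $\cU_l$, so it is ergodic and has entropy at most $h$. By upper semi-continuity its entropy is at least $h$.
\end{proof}

\section{Preliminaries of analytic vector fields}

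From now on $\mu$ is ergodic and $h=h_\mu(X)>0$. After a constant time change, $\mu$ is ergodic for $f=\phi_1$ \cite{PS}. Fix $\lambda>0$ such that all nonzero exponents have absolute value larger than $2\lambda$. We discard null sets without comment.

A positive measurable function is {\it tempered} if it varies subexponentially along almost every orbit. Recall that a coboundary which is bounded on one side by an integrable function has integral zero. Hence a function that changes by a bounded factor under $f$, such as $|X|$, is tempered.

By the theorems of Luzin and Egorov, there are compact sets of measure arbitrarily close to one on which finitely many given measurable objects are continuous and finitely many given asymptotic estimates are uniform. We call them {\it regular sets}.

\subsection{Charts and partitions}

Let $\cJ^k_x$ be the space of $k$-jets at $x$ of local first integrals of $X$ that vanish at $x$. Split it as $V^u\oplus V^c\oplus V^s$, by grouping the Oseledets spaces on which the pull-back by $f^n$ has positive, zero and negative growth rate. Choose coordinates on a normal section at $x$ whose $k$-jets lie in Oseledets spaces, use Lyapunov norms, and rescale by a tempered factor. As usual in Pesin theory, for each $k$ and each small $\epsilon$ this gives {\it charts of order $k$}. They are analytic sections $\Psi_x$ transverse to $X$, with $\Psi_x(0)=x$ and with coordinates $v=(u,c,s)$ in the maximum norm, which have the following properties.

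\begin{itemize}
\item[(C1)] There is a function $K\ge1$ with $K\circ f^{\pm1}\le e^\epsilon K$. The map $\Psi_x$ is $1$-Lipschitz. The projection of $B(x,1/K(x))$ to the chart along the flow, and the time it takes, are $K(x)$-Lipschitz.
\item[(C2)] For $|v|\le1$ one has $\phi_{1+\theta}(\Psi_x(v))=\Psi_{fx}(F_x(v))$ with $|\theta|\le|v|$. On a larger complex ball, $F_x^{\pm1}$ are holomorphic and $\epsilon$-close in $C^1$ to bounded block diagonal linear maps. The linear part of $F_x$ expands $u$ and contracts $s$ by at least $e^{2\lambda}$, and changes $|c|$ by a factor at most $e^\epsilon$.
\item[(C3)] The $k$-jets of $u,c,s$ lie in $V^u,V^c,V^s$.
\end{itemize}

The growth rate of a monomial in these coordinates is the sum of the rates of its factors. So $F_x$ contains only resonant monomials up to order $k$. With $g_x(c)=F^c_x(0,c,0)$, this gives
\begin{equation}\label{eq:normal}
\begin{gathered}
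F_x^u(0,c,s)=O(|v|^{k+1}),\qquad F_x^s(u,c,0)=O(|v|^{k+1}),\\
F^c_x(v)=g_x(c)+O(|u||s|+|v|^{k+1}).
\end{gathered}
\end{equation}
We write $g_x^N$ for the composition of the maps $g$ along $N$ steps.

\begin{lemma}\label{Lem:orbits}
Let $v_i=(u_i,c_i,s_i)$, $0\le i\le N$, satisfy $v_{i+1}=F_{f^ix}(v_i)$ and $|v_i|\le1$. Then $|v_i|\le e^{C\epsilon i}|v_0|+e^{-\lambda(N-i)}$. If all $|v_i|\le r\le e^{-C\epsilon N}$, then
$$|u_0|+|s_N|+|c_N-g_x^N(c_0)|\le CNe^{C\epsilon N}(r^{k+1}+e^{-\lambda N}).$$
\end{lemma}

\begin{proof}
If $|u_i|\ge|(c_i,s_i)|$, this persists and $u$ grows by $e^\lambda$ at each later step. Otherwise $(c,s)$ has dominated at all earlier steps, where it grew by at most $e^{C\epsilon}$. This gives the first bound. By \eqref{eq:normal}, $|s_i|\le e^{-\lambda i}+Cr^{k+1}$ and $|u_i|\le e^{-\lambda(N-i)}+Cr^{k+1}$. Insert these in the formula for $F^c$ and sum the errors.
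\end{proof}

Let $\xi^s,\xi^u$ be the measurable partitions of Ledrappier and Strelcyn \cite{LS}, subordinate to $W^s,W^u$, with conditional measures $\mu^s_x,\mu^u_x$. The partitions $\xi^s_n=f^n\xi^s$ and $\xi^u_n=f^{-n}\xi^u$ refine to points. Their atoms are the {\it cylinders of depth $n$}, and each cylinder carries its conditional probability measure. For $x$ in a regular set, the sets $f^i\xi^s_n(x)$ for $i\ge0$, and $f^i\xi^u_{2n}(x)$ for $i\le n$, have diameter $O(e^{-\lambda n})$. So do $\xi^u_n(x)$ and $f^{-n}\xi^u(x)$.

For a partition $\cP$ put $\cP^n=\bigvee_{i=0}^{n-1}f^{-i}\cP$, and call its atoms {\it words}. We use two standard facts.

\begin{itemize}
\item[(P1)] Let $\rho>0$, and let $K$ be bounded on $\Gamma$. Every finite partition has a refinement $\cP$ of finite entropy such that $d(f^ix,f^iy)\le\rho/K(f^ix)$ for $x\in\Gamma$, $y\in\cP^n(x)$ and $0\le i<n$ \cite{Man,LY}.
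\item[(P2)] If $\cP$ has finite entropy, then $-\frac1n\log\mu^u_x(\cP^n(x))\to h_\mu(f,\cP)$ almost everywhere. The same holds for $f^{-1}$ and $\mu^s_x$.
\end{itemize}

To see (P2), let $\ell_n(\cP)=\mu^u_x(\cP^n(x))/\mu(\cP^n(x))$. By \cite{LY}, the conditional measures of small unstable Bowen balls decay at a rate close to $h$. So $\ell_n(\cP')$ grows at an arbitrarily small rate on $\Gamma$, for a refinement $\cP'$ of $\cP$ with the property in (P1). The functions $\ell_n(\cP)/\ell_n(\cP')$ and $1/\ell_n(\cP)$ have integral at most one. Now apply the Borel--Cantelli lemma and the Shannon--McMillan--Breiman theorem.

\subsection{Zariski closures of conditional measures}

\begin{lemma}\label{Lem:closure}
Let $m$ be an ergodic measure of an analytic diffeomorphism $g$ of a closed manifold. There is a measurable $g$-invariant family of germs of analytic submanifolds $Z_x\subset W^s(x)$, of tempered size, with the following properties for almost every $x$. Almost every point of $W^s(x)$ near $x$ lies on $Z_x$, and every analytic set of dimension less than $\dim Z_x$ is $m^s_x$-null.
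\end{lemma}

\begin{proof}
Let $d$ be the least dimension of an analytic disc charged by $m^s_x$, for a set of $x$ of positive measure. Analytic sets of smaller dimension are countable unions of discs, so they are null.

If a $d$-disc $D$ is charged, then for almost every $y\in D$ the conditional measure of $D$ in $\xi^s_n(y)$ tends to one. The points $y$ that lie on a disc with this property form an invariant set, which therefore has full measure. Two such discs meet in a set of dimension $d$ at $y$, so they have the same germ $Z_y$. The family is invariant by uniqueness. It is measurable by the measurable selection theorem, since discs are parametrized by a separable space of holomorphic maps.

Let $r(x)\le 1$ be the largest radius over which $Z_x$ extends as a holomorphic graph of slope at most one over its tangent space. Call this graph $Z^{\rm loc}_x$. The ratio $r(gx)/r(x)$ is bounded above and below, so $r$ is tempered.

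Let $\tilde Z_x$ be the set of $z\in W^s(x)$ with $g^nz\in Z^{\rm loc}_{g^nx}$ for all large $n$. Near $x$ it coincides with $Z^{\rm loc}_x$, because there $d(g^nx,g^nz)$ is much smaller than $r(g^nx)$ for all $n\ge0$. By invariance, $m^s_{g^{-n}x}(\tilde Z_{g^{-n}x})$ is the conditional measure of $\tilde Z_x$ in $\xi^s_n(x)$, which tends to one. Poincar\'e recurrence gives $m^s_x(\tilde Z_x)=1$.
\end{proof}

Applying the lemma to $f$ and $f^{-1}$ gives germs $Y^s_x$ and $Y^u_x$. We use the same names for their projections to a chart.

\subsection{Formal integrability}

We need Ledrappier's invariance principle.

\begin{theorem}[\cite{Led}, see also \cite{BEFRH}]\label{Thm:invariance}
Let $S$ be a measurable invariant subbundle of a smooth linear cocycle over $(f,\mu)$. For almost every $x$ and $\mu^s_x$-almost every $y$, the distance between $S_{f^nx}$ and $S_{f^ny}$ tends to zero exponentially.
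\end{theorem}

The principle is usually stated as the invariance of $S$ under the stable holonomies between corresponding Oseledets spaces. This gives the form above. Indeed, the Oseledets spaces are H\"older continuous with tempered constants, and on each of them the cocycle is conformal up to subexponential factors. So the holonomy from $f^nx$ to $f^ny$ is exponentially close to the identity.

For each $j\le k$ we have five invariant subbundles of the bundle of $j$-jets of functions: $V^u,V^c,V^s$, and the ideals of $Y^u$ and $Y^s$ in $\cJ^j$. Together they define a point $\hat x$ of a closed analytic manifold $\hat M_k$, which is a fibre product of Grassmann bundles over $M$. The map $f$ induces an analytic diffeomorphism $\hat f$ of $\hat M_k$, and $x\mapsto\hat x$ lifts $\mu$ to an isomorphic invariant measure.

By Theorem \ref{Thm:invariance}, typical points lie on the same stable manifold exactly when their lifts do, and likewise for unstable manifolds. So an atom of $\xi^s$ or $\xi^u$ and the corresponding atom for $\hat f$ meet in a set of positive conditional measure in both. When $k$ is fixed we use the partitions of $\hat f$, for which the facts above remain true, and we identify a cylinder with its lift.

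Lemma \ref{Lem:closure} for $\hat f^{\pm1}$ gives germs $Z^s_k,Z^u_k$ at $\hat x$. The projections $Z^s_k\to Z^s_j\to Y^s_x$ have full generic rank, since sets of smaller dimension are null. Their critical sets are null too, so they are submersions at almost every $\hat x$. The same holds for $Z^u_k$.

Fix $x$ and a chart at $x$. For $p\in\hat M_k$ near $\hat x$ choose, analytically in $p$, coordinates $(u_p,c_p,s_p)$ on the chart centered at the base point of $p$, and polynomial graphs $Y^u(p),Y^s(p)$ of degree $k$. We require that for $p=\hat y$ the coordinates satisfy (C3) at $y$, and that the graphs are the Taylor approximations of $Y^u_y,Y^s_y$. Such a choice is obtained by projecting fixed jets linearly to the subspaces that make up $p$.

For $(p,q)$ near $(\hat x,\hat x)$ define two points by
$$\beta^u(p,q):\ s_p=c_p=u_q=0,\qquad\qquad\beta^s(p,q):\ s_p=c_q=u_q=0 .$$
Put $\Delta_k(p,q)=c_q(\beta^u)$; its norm is comparable to $|\beta^u-\beta^s|$. Let $D^u_k(p,q)$ be the value at $\beta^u$ of the defining equations of $Y^u(p)$. Let $D^s_k(p,q)$ be the value at $\beta^s$ of those of $Y^s(q)$.

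We regard these three vector functions as germs on $Z^s_k\times Z^u_k$, with maximal ideal $\mm$. Modulo $\mm^{k+1}$, a change of the choices multiplies each of them by an invertible matrix. So the condition that one of them lies in $\mm^{k+1}$ is invariant under $f$, and it holds almost everywhere or almost nowhere.

Modulo $\mm^{k+1}$ the three functions vanish on the {\it axes} $p=\hat x$ and $q=\hat x$, where $\beta^u$ and $\beta^s$ reduce to the base point of $q$ and of $p$ respectively. Modulo $\mm^{j+1}$ they are, up to invertible matrices, the pull-backs of the functions of order $j\le k$.

\begin{definition}\label{Def:integrable}
The measure $\mu$ is {\it formally integrable} if $\Delta_k\in\mm^{k+1}$ almost everywhere, for every $k$.
\end{definition}

\subsection{Measures carried by shadowing orbits}

\begin{lemma}\label{Lem:shadow}
Given $\varepsilon>0$ and a neighborhood $\cU$ of $\mu$, there are a finite partition $\cQ$ with $h_\mu(f,\cQ)>h-\varepsilon$, a number $\delta_0>0$, and sets $T_n$ with $\mu(T_n)\to1$, such that the following holds for large $n$. Let $(x_i,z_i,t_i)$ be an ergodic stationary process with $\Pr(x_0\notin T_n)\le\delta_0$ and
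\begin{equation}\label{eq:shadow}
z_{i+1}=\phi_{t_i}(z_i),\quad |t_i-n|\le\delta_0,\quad d(\phi_tz_i,\phi_tx_i)\le\delta_0\ \text{ for }t\in[\delta_0n,n].
\end{equation}
Then the orbit of $z_0$ equidistributes to an ergodic measure $\nu\in\cU$, and $|h_\nu(X)-h^*/n|<\varepsilon$, where $h^*$ is the entropy of the process $\cQ^n(x_i)$.
\end{lemma}

\begin{proof}
The map $f$ is asymptotically entropy expansive \cite{Buz}. So by \cite{Bow} there is a finite partition $\cQ'$ with $\mu$-null boundary such that $h_\nu(f)\le h_\nu(f,\cQ')+\varepsilon/2$ for every invariant $\nu$. Choose $\cQ$ with $\mu$-null boundary and very small diameter, and then $\delta_0$ much smaller still. Let $T_n$ consist of the points whose empirical measures up to time $n$, for $f$ and for the flow, are very close to $\mu$. Then $\nu$ is close to $\mu$. It is ergodic, being a factor of the special flow over the process with roof $t_0$.

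Recording the times $t_0+\dots+t_i$ to within $\delta_0$ costs $O(n^{-1}\log n)$ entropy per unit time. Given this record, the words $\cQ^n(x_i)$ determine the $\cQ'$-itinerary of the orbit, except at a set of times of density $O(\delta_0)$ and at the visits to the $C\diam\cQ$-neighborhood of $\partial\cQ'$.

Conversely, the record and the itinerary for a partition of diameter $\delta_0$ determine the words $\cQ^n(x_i)$. The exceptions are a proportion $O(\delta_0)$ of the letters and the visits to the $C\delta_0$-neighborhood of $\partial\cQ$. By our choices, the two exceptional densities are as small as we please compared with $1/\log\#\cQ'$ and $1/\log\#\cQ$ respectively. Fano's inequality and Abramov's formula give the estimate.
\end{proof}

\section{An oscillatory estimate for conditional measures}\label{Sec:oscillatory}

In this section $k$ is fixed, and $\ee(x)=\exp(\sqrt{-1}\,x)$.

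\subsection{Preliminaries of holomorphic contractions}

Take Lyapunov charts on $Z^s_k$ for $\hat f$, and on $Z^u_k$ for $\hat f^{-1}$. They are defined on a product $\BB$ of complex unit balls, one for each Oseledets space. The chart maps send a neighborhood of $\overline\BB$ into a fixed compact part of $\BB$. They can be taken as close as we wish to block diagonal linear maps that contract each block at almost exactly its Lyapunov rate.

Let $\cB^s_i(y)$ be the image under $\hat f^i$ of the chart at $f^{-i}y$, and define $\cB^u_i(y)$ symmetrically. These are nested complex neighborhoods of $\hat y$. For a function $\Phi$ holomorphic on $\cB^s_i(y)\times\cB^u_j(y')$, let $W_{y,y'}(\Phi;i,j)$ be the supremum there of the {\it mixed part}
$$|\Phi(p,q)-\Phi(p,\hat y')-\Phi(\hat y,q)+\Phi(\hat y,\hat y')| .$$

\begin{lemma}\label{Lem:doubling}
Let $\chi>0$ lie outside the discrete semigroup generated by the contraction rates. If the charts are close enough to linear, there is $C_0$ with the following property. Let $\cB_i$ be $\cB^s_i(y)$, or $\cB^u_i(y')$, or their product. Let $F$ be bounded and holomorphic on $\cB_{i_0}$, with values in a Banach space, and put $s_i=\sup_{\cB_i}|F|$. If $s_i>C_0e^{-\chi(i-i_0)}s_{i_0}$ for some $i>i_0$, then
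$$s_{l'}\ge C_0^{-1}e^{-\chi(l'-l)}s_l\qquad\text{for all }l'\ge l\ge i.$$
\end{lemma}

\begin{proof}
In the chart of depth $l>i_0$, expand $F$ into terms that are homogeneous in each block. Let $a_l$ be the sum of the sup norms of the terms whose total contraction rate is below $\chi$, and $b_l$ the sum for the other terms. By Cauchy's estimates $s_l\le a_l+b_l\le Cs_{l-1}$. For some $\gamma>0$,
$$a_{l+1}\ge e^{-\chi+\gamma}a_l-\epsilon'(a_l+b_l),\qquad b_{l+1}\le e^{-\chi-\gamma}b_l+\epsilon'(a_l+b_l),$$
where $\epsilon'$ tends to zero with the nonlinearity. So $a_l\le b_l$ implies $b_{l+1}\le e^{-\chi}b_l$, and $a_l>b_l$ implies $a_{l+1}\ge e^{-\chi}a_l>b_{l+1}$. For large $C_0$, the hypothesis forces the second case at some $l\le i$, and then it holds forever.
\end{proof}

Let $e^{\Lambda_j}$ bound the derivatives of $\hat f^{\pm1}$ on $\hat M_j$. The rate $\chi$ in the next lemma depends on $j$ but can be bounded independently of $k$. This will be essential.

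\begin{lemma}\label{Lem:lower}
Let $\Phi_x(p,q,\omega)$ be a measurable family of analytic germs at $(\hat x,\hat x,0)$, where $p,q\in\hat M_k$ and $\omega$ is an auxiliary parameter. Suppose that on $Z^s_k\times Z^u_k$ the leading form of $\Phi_x(\cdot,\cdot,0)$ has degree at most $j\le k$, vanishes on the axes, and is pulled back from $Z^s_j\times Z^u_j$. Let $\chi>j\Lambda_j$ be as in Lemma \ref{Lem:doubling}.

Then for each regular set $\Gamma$ there is $b>0$ such that, for $x,y,y'\in\Gamma$ within distance $b$ and for $|\omega|\le b$, the numbers $W_l=W_{y,y'}(\Phi_x(\cdot,\cdot,\omega);l,l)$ satisfy
$$W_l\ge be^{-\chi l},\qquad W_{l'}\ge be^{-\chi(l'-l)}W_l\qquad(l'\ge l\ge1/b).$$
\end{lemma}

\begin{proof}
First let $y=y'=x$ and $\omega=0$. In the charts of depth $i$, the leading form is a fixed form composed with the derivatives of $\hat f^{\pm i}$ on $\hat M_j$ and with the projections from the charts at $f^{\mp i}x$. These projections are uniformly surjective for infinitely many $i$. For those $i$ we get $W_i\ge c\,e^{-j\Lambda_ji}$. So the hypothesis of Lemma \ref{Lem:doubling} holds for some $i_0<i$. It is an open condition on $(x,y,y',\omega)$, and $\Gamma$ is compact.
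\end{proof}

\subsection{Decay of oscillatory kernels}

\begin{proposition}\label{Prop:decay}
Let $\chi,\eta>0$. For charts close enough to linear, one can choose the partitions $\xi^s,\xi^u$ and a number $\delta>0$ so that the following holds for every regular set $\Gamma$ and all large $n$.

Let $I_0,J_0$ be a stable and an unstable cylinder of depth $n$, and let $P\subset I_0\cap\Gamma$ and $Q\subset J_0\cap\Gamma$. Let $\Phi$ be a real analytic function near $I_0\times J_0$. Suppose that for all $(y,y')\in P\times Q$, with $n'=\lfloor(1+\eta)n\rfloor$,
$$W_{y,y'}(\Phi;\lfloor n/2\rfloor,\lfloor n/2\rfloor)\le e^{5\chi n},\qquad W_{y,y'}(\Phi;n',n')\ge1 .$$
Then the kernel $1_{P\times Q}\,\ee(\Phi)$ has norm at most $e^{-\delta n}$ from $L^2(J_0)$ to $L^2(I_0)$.
\end{proposition}

\begin{proof}
{\it Step 1: a definite gain on many rectangles.} Take charts for which Lemma \ref{Lem:doubling} also holds with a rate $\chi'>10\chi+3$. Fix $(y,y')\in P\times Q$ and write $W(i,j)$. Apply that lemma in one variable, with values in the bounded functions of the other. Together with the Schwarz lemma, it gives $c>0$ depending only on the charts, such that
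\begin{equation}\label{eq:steps}
c\,W(i,j)\le W(i+1,j),\ W(i,j+1)\le(1-c)W(i,j).
\end{equation}
The upper bound holds for all $i,j\ge n$, and the lower bound holds when also $W(i,j)\ge e^{-n}$.

Replace $\xi^s,\xi^u$ by partitions of a large fixed depth. We can then fix a regular set $G$, of measure as close to one as we need, on which both atoms lie in $\frac12\BB$ and have diameter at most one. On $G$ the charts and the conditional measures vary continuously, and the atoms contract uniformly.

On a stable cylinder $I$ of depth $i$ put $d_I(p,p')=d(\hat f^{-i}p,\hat f^{-i}p')$. For an unstable cylinder $J$ let
$$\omega(I,J)=\sup_{q,q'\in J}\Lip_{d_I}\big(\Phi(\cdot,q)-\Phi(\cdot,q')\big).$$
Call $(I,J)$ {\it useful} if $\omega(I,J)\le1$ and the kernel $\ee(\Phi)$ on $I\times J$ has norm at most $1-c_1$.

\begin{claim*}
One can choose $G$ and $c_1>0$ so that, for each $(y,y')\in P\times Q$, at least nine tenths of the $i\in[n,n']$ have the following property: $f^{-i}y\in G$, and $(\xi^s_i(y),J)$ is useful for some cylinder $J\subset J_0$ containing $y'$.
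\end{claim*}

\begin{proof}[Proof of the claim]
Suppose that $f^{-i}y$ and $f^jy'$ lie in $G$, and let $I=\xi^s_i(y)$, $J=\xi^u_j(y')$. Cauchy's estimate gives $\omega(I,J)\le W(i,j)/c_0$, with $c_0\in(0,1)$ depending on $G$.

For $i\in[n,n']$ let $j(i)$ be the least $j\ge n$ with $W(i,j)\le c_0$. By the hypotheses and \eqref{eq:steps}, we have $n'<j(i)\le Cn$ and $W(i+1,j(i)+1)\ge c^3c_0$, and the map $i\mapsto j(i)$ is at most $C$-to-one. Here $C$ does not depend on $G$. So if $\mu(G)$ is close enough to one, the ergodic theorem shows that $f^{-i}y$ and $f^{j(i)}y'$ both lie in $G$ for nine tenths of the $i$.

For these $i$, read the mixed part of $\Phi$ in the charts of depths $i$ and $j(i)$. It belongs to a compact family of nonzero holomorphic functions on $\BB\times\BB$, bounded by one and vanishing on the axes. The fourth power of the norm of the kernel is at most
$$\int_{I^2\times J^2}\cos\big(\Phi(p,q)-\Phi(p',q)-\Phi(p,q')+\Phi(p',q')\big).$$
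If this were equal to one, the argument of the cosine would vanish almost everywhere. By Lemma \ref{Lem:closure} it would vanish identically, which is false. Compactness of the family and of $G$ gives $c_1$.
\end{proof}

{\it Step 2: the gains multiply.} Let $\theta=c_1/20$. Choose depths $i_l\in[n+2l\ell,n+(2l+1)\ell)$, for all $l\ge0$ such that this interval lies in $[n,n']$. Call $\xi^s_{i_l}(y)$ {\it active} if $y\in P$ and $f^{-i_l}y\in G$. The {\it children} of an active cylinder $I$ are the maximal active cylinders of greater depth in $I$. We fix $\ell$ so large that $d_I\le\theta d_{I'}$ on every child $I'$.

For active $I$, let $\cJ(I)$ be the family of maximal cylinders $J\subset J_0$ with $\omega(I,J)\le\theta$. It covers $Q$. Fix $w\in L^2(J_0)$ supported on $Q$, mark a point $q_J$ in each cylinder, and put
$$F_J(p)=\int_Jw(q)\,\ee\big(\Phi(p,q)-\Phi(p,q_J)\big).$$
We construct numbers $N(I,J)$, for $J\in\cJ(I)$, such that
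\begin{equation}\label{eq:invariant}
\sup_I|F_J|\le N(I,J),\qquad\Lip_{d_I}F_J\le4\theta N(I,J).
\end{equation}
For maximal active $I$ we take $N(I,J)^2=\int_J|w|^2$.

Suppose that the numbers are given for $I$. For a cylinder $J'$ not strictly inside a member of $\cJ(I)$, let $\bar N(J')^2$ be the mean of $N(I,J)^2$ over $J'$, with value zero off the members of $\cJ(I)$. The function $F_{J'}$ is the mean of the functions $\ee(\Phi(\cdot,q_J)-\Phi(\cdot,q_{J'}))F_J$. Hence $|F_{J'}|\le\bar N(J')$ on $I$, and on each child $I'$
\begin{equation}\label{eq:lip}
\Lip_{d_{I'}}F_{J'}\le\big(\omega(I',J')+4\theta^2\big)\bar N(J').
\end{equation}

Let $J^*$ be a maximal cylinder such that $(I,J^*)$ is useful. It is not contained in a member of $\cJ(I)$, since there the kernel has norm at least $1-\theta$. Fix $p_0\in I$. For $p\in I$ and $q\in J\in\cJ(I)$, \eqref{eq:invariant} gives
$$\ee(\Phi(p,q_J))F_J(p)=\ee(\Phi(p,q))\,\ee\big(\Phi(p_0,q_J)-\Phi(p_0,q)\big)F_J(p_0)$$
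up to an error $5\theta N(I,J)$. Averaging over $J^*$, we get $\|F_{J^*}\|_{L^2(I)}\le(1-c_1+5\theta)\bar N(J^*)$.

Let $a(p)\le1$ be the supremum of $|F_{J^*}|/\bar N(J^*)$ over the child containing $p$, or its value at $p$ if there is no such child. (Take $a=0$ if $\bar N(J^*)=0$.) Since $\omega(I',J^*)\le\theta$, \eqref{eq:lip} gives $\|a\|_{L^2(I)}\le1-c_1+7\theta$. Put $\gamma_I(p,q)=(1+a(p)^2)/2$ if $q$ lies in such a $J^*$, and $\gamma_I(p,q)=1$ otherwise. In the first case the mean of $\gamma_I(\cdot,q)$ over $I$ is at most $1-c_1/4$.

For a child $I'$, each $J^*$ and each member of $\cJ(I)$ lies in some $J'\in\cJ(I')$. Define $N(I',J')^2$ as the mean of $\gamma_IN(I,J)^2$ over $J'$. The first bound in \eqref{eq:invariant} follows from the Cauchy--Schwarz inequality. The second follows from \eqref{eq:lip} and $\gamma_I\ge1/2$. Unwinding the recursion, we obtain for $p\in P$
\begin{equation}\label{eq:product}
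\Big|\int_{J_0}w(q)\ee(\Phi(p,q))\Big|^2\le\int_{J_0}|w(q)|^2\prod_{I\ni p\text{ active}}\gamma_I(p,q).
\end{equation}

{\it Step 3: the choice of depths.} Let $\nu(p,q)$ be the number of active $I\ni p$ such that $(I,J)$ is useful for some $J\ni q$. Integrating over the children successively shows that, for fixed $q$, the product in \eqref{eq:product} times $(1-c_1/4)^{-\nu(p,q)}$ has integral at most one in $p$.

Now choose the $i_l$ independently and uniformly in their intervals. By the claim and Hoeffding's inequality, there is $c_2>0$ such that, for each $(p,q)\in P\times Q$, we have $\nu(p,q)\ge c_2n$ with probability at least $1-e^{-c_2n}$. Integrate \eqref{eq:product} over $P$ and average over the depths. The square of the norm is at most $(1-c_1/4)^{c_2n}+e^{-c_2n}$.
\end{proof}

\section{Intermediate entropies in the integrable case}\label{Sec:integrable}

In this section we prove Proposition \ref{Prop:integrable}. The number $c(\mu)$ is arbitrary.

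\subsection{Formal leaves}

The first lemma holds for every $\mu$. It says that the quadrilaterals always close formally in the hyperbolic directions.

\begin{lemma}\label{Lem:hyperbolic}
$D^u_k$ and $D^s_k$ lie in $\mm^{k+1}$ almost everywhere, for every $k$.
\end{lemma}

\begin{proof}
Suppose $D^u_j\notin\mm^{j+1}$. Take $k\ge j$ with $\lambda k\ge20(j\Lambda_j+1)$, and $\chi\in(j\Lambda_j,j\Lambda_j+1)$ as in Lemma \ref{Lem:doubling}. A component $D$ of $D^u_k$ of lowest order satisfies the hypotheses of Lemma \ref{Lem:lower}.

Let $x$ lie in a regular set $\Gamma$. Proposition \ref{Prop:decay}, with $\eta=1$, applies to $\zeta D$ on $\xi^s_n(x)\times\xi^u_n(x)$ whenever $e^{3\chi n}\le|\zeta|\le e^{4\chi n}$. A finite measure $\sigma$ on $\RR$ satisfies $\sigma[-1/T,1/T]\le CT^{-1}\int_{-T}^T|\hat\sigma|$. So, for some $\delta'>0$ independent of $\Gamma$ and for large $n$,
\begin{equation}\label{eq:small}
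\Pr\big\{(y,x')\in\xi^s_n(x)\times\xi^u_n(x):\ y,x'\in\Gamma,\ |D(\hat y,\hat x')|\le e^{-4\chi n}\big\}\le e^{-\delta'n}.
\end{equation}

We contradict this by counting. Take charts of order $k$ with $k\epsilon$ much smaller than $\delta'$ and $\lambda$. Take $\cP$ as in (P1), let $h'=h_\mu(f,\cP)$, and let $n_1$ be a large constant. Call a pair $x$, $x'\in\xi^u_n(x)$ {\it good} if $x$, $x'$, $f^{n-n_1}x'$ and $f^nx'$ lie in $\Gamma$. Its {\it label} is the $\cP$-itinerary of $x'$ from time $n-n_1$ to time $kn$. Good pairs have probability at least $1/2$, and they have at most $e^{(k-1)n(h'+\epsilon)}$ labels.

Let $m_x(\ell)$ be the conditional probability, given $x$, of a good pair with label $\ell$. By (P2), $m_x(\ell)\le e^{-(k-1)n(h'-\epsilon)}$. Let $x,y$ be independent in a random stable cylinder of depth $n$. By the Cauchy--Schwarz inequality, the expectation of $\sum_\ell m_x(\ell)m_y(\ell)$ is at least $\frac14e^{-(k-1)n(h'+\epsilon)}$. So for some $x\in\Gamma$, the following event on $(y,x')$ has probability at least $e^{-2k\epsilon n}/4$: the pair $(x,x')$ is good, and some good pair $(y,y')$ has the same label.

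In this event $d(x',y')\le Ce^{-\lambda n}$, and the orbit of $y'$ stays in the charts of $x'$ until time $kn$. After time $n-n_1$ this follows from (P1). Before that time, the triangle inequality through $f^ix$ and $f^iy$ gives $d(f^ix',f^iy')\le Ce^{-\lambda(n-i)}$, while $K(f^ix')\le Ce^{\epsilon(n-i)}$.

Lemma \ref{Lem:orbits}, with $r=e^{-\lambda n/2}$ and $N=(k-1)n$, now gives $|u_{\hat x'}(y')|\le e^{-\lambda kn/3}$. Also $y'\in Y^u_y$. So $y'$ satisfies the equations of $\beta^u(\hat y,\hat x')$ and of $Y^u(\hat y)$ up to $O(e^{-\lambda kn/3})$. Hence $|D(\hat y,\hat x')|\le e^{-4\chi n}$, which contradicts \eqref{eq:small}. For $D^s_k$, reverse time.
\end{proof}

Assume now that $\mu$ is formally integrable. On a chart at $x$ take coordinates $(a,b,w)$ in which $Y^u_x$ is the $a$-plane and $Y^s_x$ is the $b$-plane.

\begin{lemma}\label{Lem:formal}
There is a unique formal graph
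$$L^s_x:\quad w=\sum_{n\ge1}\Phi_n(b)[a],$$
with $\Phi_n$ homogeneous of degree $n$ in $a$ and analytic in $b$, with the following property. For each $j$, it is tangent to order $j$ to $Y^u_y$ at $y$, for $\mu^s_x$-almost every $y$ whose lift to $\hat M_j$ is near $\hat x$. The formal graph $L^u_x$ along $Y^u_x$, defined symmetrically, has the same Taylor series at $x$.
\end{lemma}

\begin{proof}
Choose analytic sections $\sigma^s_k:Y^s_x\to Z^s_k$ and $\sigma^u_k:Y^u_x\to Z^u_k$ through $\hat x$, compatible as $k$ varies. The sets
$$L^s_k=\bigcup_bY^u(\sigma^s_k(b)),\qquad L^u_k=\bigcup_aY^s(\sigma^u_k(a))$$
are analytic graphs over $(a,b)$. For $j\le k$, the graphs $L^s_k$ and $L^s_j$ agree to order $j$ in $a$. This defines $L^s_x$.

By Lemma \ref{Lem:hyperbolic} and formal integrability, the point $\beta^u(p,\sigma^u_k(a))$ lies on both $Y^u(p)$ and $Y^s(\sigma^u_k(a))$, modulo terms of order $k+1$ in $(p,a)\in Z^s_k\times Y^u_x$. As $a$ varies, this point parametrizes $Y^u(p)$. So the equation of $L^u_k$, evaluated on $Y^u(p)$, vanishes to order $k+1$ in $(p,a)$. Taking $p=\sigma^s_k(b)$ shows that $L^s_k$ and $L^u_k$ have the same $k$-jet at $x$. So the same vanishing holds for the equation of $L^s_k$.

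The $j$-jet in $a$ of this last expression is an analytic function on $Z^s_j$ that does not depend on $k\ge j$. It vanishes to order $k+1-j$ for every $k$, so it is zero. This is the required tangency. Finally, the first difference $\Phi_n-\Phi_n'$ between two such graphs vanishes on a set of $b$ of positive measure, so it vanishes identically by Lemma \ref{Lem:closure}.
\end{proof}

By uniqueness, $L^s$ is invariant under $f$, and $L^s_y$ agrees to order $j$ with $L^s_x$ for almost all $y$ with $\hat y$ near $\hat x$ in $\hat M_j$.

\subsection{Convergence of the leaves}

\begin{lemma}\label{Lem:convergence}
For almost every $x$ the graph $L^s_x$ converges.
\end{lemma}

\begin{proof}
The germ $Y^s_x$ together with the $2$-jet of $L^s_x$ along it has tempered size, as in Lemma \ref{Lem:closure}. So we can take tempered charts $(a,b,w)$ in which $Y^s_x$ is the $b$-plane and $\Phi_1=\Phi_2=0$. The chart maps are uniformly holomorphic and close to linear. They expand $a$ by at least $e^{3\lambda/2}$, and send a neighborhood of the closed complex unit ball $\overline\BB$ of the $b$-plane into a smaller concentric ball $\BB'$.

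Pulling back from a late time shows that each $\Phi_n$ is holomorphic and bounded on $\BB$. In the same way, Theorem \ref{Thm:invariance} shows that $L^s_x$ and $L^s_y$ agree to all orders at almost every $y\in\frac12\BB$. Put
$$v_{k,x}(b)=\max_{3\le n\le k}\frac{\log^+\|\Phi_n(b)\|}{n-2},\qquad m_k(x)=\sup_\BB v_{k,x},\qquad d_k(x)=m_k(x)-\sup_{\BB'}v_{k,x}.$$
The functions $v_{k,x}$ are plurisubharmonic. We must show that $m_k(x)$ is bounded in $k$.

{\it Step 1: changes of coordinates.} Let $H$ be a holomorphic map between two such coordinate systems, which carries the $b$-plane to the $b$-plane and the formal graph $\Phi$ to $\Phi'$. Suppose that $v_k\le m$ on a domain $U$ over which $H$ expands $a$ by at least $E$. Let $U'$ be compact in $H(U)$. There is a constant $C_H$, independent of $k$, such that for $e^m\ge C_H$
\begin{equation}\label{eq:transform}
\|\Phi'_n\|\le C_He^{-2m}(8e^m/E)^n\quad\text{on }U',\qquad n\le k.
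\end{equation}
Indeed, the graph truncated at order $k$ has height at most $e^{-2m}$ over $|a|\le e^{-m}/2$. After rescaling $a$ by $e^m$, the map that $H$ induces on $(a,b)$ is $O(e^{-m})$-close to one that is linear in $a$. So the image contains a graph of height $O(e^{-2m})$ over $\{|a|\le Ee^{-m}/8\}\times U'$. This graph agrees with $\Phi'$ to order $k$, and Cauchy's estimate gives \eqref{eq:transform}. If $H$ is a composition of $l$ chart maps and $U'$ is a centered ball of radius $e^{-Cl}$, we can take $C_H\le e^{C'l}$.

Apply this to one inverse chart map, increasing $m$ by a constant if necessary. We get
$$m_k(x)\le m_k(fx)-d_k(fx)+C.$$
So $\int d_k\,d\mu\le C$. By ergodicity, if the lemma fails then $m_k\to\infty$ almost everywhere. We assume this.

Applying \eqref{eq:transform} to $l$ forward chart maps gives $v_{k,x}\le m_k(f^{-l}x)+Cl$ on a centered ball of radius $e^{-Cl}$. The supremum of a plurisubharmonic function over concentric balls is convex in the logarithm of the radius. Hence
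\begin{equation}\label{eq:drop}
m_k(f^{-l}x)-m_k(x)\ge-Cl\,(d_k(x)+1)\qquad(l\ge1).
\end{equation}

Finally, let $y\in\frac12\BB$ be typical. Apply \eqref{eq:transform} to the map from the chart at $f^{-l}y$ to the chart at $x$. The factor $C_H^{1/(n-2)}$ matters only for boundedly many $n$, and these terms do not affect the bound once $m_k(f^{-l}y)$ is large. So for $l\ge l(x,y)$ and $k\ge k(x,y,l)$,
\begin{equation}\label{eq:gain}
v_{k,x}\le m_k(f^{-l}y)-\lambda l\qquad\text{on }B(y,e^{-Cl}).
\end{equation}

{\it Step 2: stationarity.} We claim that there is $c_0>0$ such that, for all $k$ and $l$,
\begin{equation}\label{eq:probability}
\mu\{m_k\circ f^{-l}-m_k\le\lambda l/2\}\ge c_0 .
\end{equation}
For $A\ge1$, let $S$ be the set where $d_k\le A$ and $m_k\circ f^{-l}-m_k>\lambda l/2$, and let $\sigma=1-\mu(S)$. Consider the first return of $f^{-l}$ to $S$. The increment of $m_k$ has integral zero. It exceeds $\lambda l/2$ when the return time is one, which happens on a set of measure at least $1-2\sigma$. By Kac's lemma the other return times have integral at most $2\sigma$. So \eqref{eq:drop} gives
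$$0\ge(1-2\sigma)\lambda/2-2C(A+1)\sigma ,$$
and $\sigma\ge c_1/A$ for a constant $c_1>0$. Since $\int d_k\,d\mu\le C$, there is $A$, in a range independent of $k$, with $\mu\{d_k>A\}\le c_1/2A$. This proves \eqref{eq:probability}.

{\it Step 3: the contradiction.} Let $x,y$ be independent in a random stable cylinder of a large fixed depth. The set of $y$ for which the conditional probability of $m_k(x)\ge m_k(y)$ is below $c_0/2$ has measure at most $c_0/2$. So \eqref{eq:probability} gives $m_k(f^{-l}y)\le m_k(x)+\lambda l/2$ with probability at least $c_0^2/4$.

Take $A'$ large. By \eqref{eq:gain}, for each large $l$ there is $k$ such that, with probability at least $c_0^2/8$,
$$y\in\tfrac12\BB,\qquad d_k(x)\le A',\qquad v_{k,x}-m_k(x)\le-\lambda l/2\ \text{ on }B(y,e^{-Cl}).$$
Fix $x$ for which this holds on a set of $y$ of measure at least $c_0^2/16$, for infinitely many $l$. The corresponding functions $v_{k,x}-m_k(x)$ are nonpositive, and their suprema over $\BB'$ are at least $-A'$. So a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $v\not\equiv-\infty$.

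A set of $y$ of positive measure occurs infinitely often along this subsequence. At such a $y$, logarithmic convexity gives $v(b)\le c\log(2|b-y|)$ for $|b-y|<1/2$, with a fixed $c>0$. So the Lelong number of $v$ at $y$ is at least $c$. By Siu's theorem \cite{Siu}, the points with this property form a proper analytic subset of $\BB$. This contradicts Lemma \ref{Lem:closure}.
\end{proof}

By symmetry $L^u_x$ converges, and by Lemma \ref{Lem:formal} it is the same germ as $L^s_x$. Its local saturation by the flow is the germ $L_x$ of Theorem \ref{Thm:B}.

\subsection{Proof of Proposition \ref{Prop:integrable}}

It remains to show that $\mu$ is flexible. Inside the leaves we can shadow. But an orbit may never return to the same leaf, so the distribution of the leaves has to be preserved exactly.

Fix $a\in(0,h)$ and $\varepsilon<h-a$. Take $\cQ,\delta_0,T_n$ from Lemma \ref{Lem:shadow}, and let $h'=h_\mu(f,\cQ)>a$. Let $\epsilon$ be very small. Use tempered charts in which $L_x=\{w=0\}$. The chart maps are uniformly hyperbolic on this plane.

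Cut a regular set $\Gamma$ of measure at least $1-\epsilon^2$ into finitely many pieces of very small diameter. Let $\zeta$ be the measurable partition of $\Gamma$ in which two points are equivalent if they lie in the same piece and have the same local leaf. The change of charts between equivalent points is close to the identity and preserves $\{w=0\}$.

Write $w^+(x)=\cQ^n(x)$ and $w^-(x)=\cQ^n(f^{-n}x)$. The partition $\zeta$ is coarser than the common refinement of the pieces and $\xi^u_l$, for large $l$, and likewise with $\xi^s_l$. Hence, by (P2), with probability tending to one on $\Gamma$ the words $w^\pm(x)$ have conditional measure at most $e^{-n(h'-\epsilon)}$ in $\zeta(x)$. Let $\mathcal W$ be a set of at most $e^{n(h'+\epsilon)}$ words whose measure tends to one.

We use random hashing, as in \cite{ILL}. Assign to the words independent uniform values $\theta(w)\in\{1,\dots,\Theta\}$, where $\Theta=\lfloor e^{n(h'-a)}\rfloor$. Suppose that a measure on words, of mass at most one, has atoms at most $e^{-n(h'-\epsilon)}$. A variance computation bounds the expected $\ell^1$ distance of its image from a uniform measure by $(\Theta e^{-n(h'-\epsilon)})^{1/2}$, which tends to zero. So for large $n$ we can fix $\theta$ with two properties:
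\begin{itemize}
\item[--] the conditional laws of $\theta(w^-)$ and $\theta(w^+)$ given $\zeta$ are at mean total variation distance less than $\epsilon^2$;
\item[--] each fibre of $\theta$ contains at most $e^{n(a+2\epsilon)}$ words of $\mathcal W$ (by Chernoff's bound).
\end{itemize}

Define a Markov chain $(x_i)$ on $M$. Put $y=f^nx_i$. If $y\notin\Gamma$, let $x_{i+1}=y$. Otherwise use a maximal coupling of the two laws on $\zeta(y)$ to draw a value $\theta'$, given $\theta(w^-(y))$. Then draw $x_{i+1}$ from the conditional measure on $\zeta(y)\cap\{\theta(w^+)=\theta'\}$. This chain preserves $\mu$.

The process $w^+(x_i)$ has entropy at least $n(a-C\epsilon)$. Indeed, when $y\in\Gamma$, the new word is drawn given only $\zeta(y)$ and a value that carries at most $\log\Theta$ information.

Outside an event of probability $3\epsilon^2$, we have $x_i\in T_n$, and $w^+(x_{i+1})$ is a word of $\mathcal W$ in the same fibre as $w^+(x_i)$. Outside a set of ergodic components of measure $3\epsilon$, the exceptional event has probability at most $\epsilon$. On these components the entropy of the words is at most $n(a+C\epsilon)$. Comparing with the average, we find one of them with $|h^*/n-a|\le C\epsilon$. Here $C$ depends only on $\cQ$.

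The shadowing lemma for the hyperbolic maps on $\{w=0\}$ gives a unique orbit near the pseudo-orbit $(f^jx_i)_{0\le j<n}$. Its distance from the pseudo-orbit is of the order of the diameter of the pieces, and it decays exponentially away from the jumps. By (C2), the time error over a block is of the same order. So \eqref{eq:shadow} holds, and Lemma \ref{Lem:shadow} gives an ergodic $\nu\in\cU$ with $|h_\nu(X)-a|<2\varepsilon$.

The orbit stays in the charts, whose distortion is tempered along the stationary pseudo-orbit. The invariant cones around the $u$- and $s$-planes show that $\nu$ has at least $\dim E^u$ positive and $\dim E^s$ negative exponents. \qed

\section{Intermediate entropies in the non-integrable case}\label{Sec:nonintegrable}

In this section we prove Proposition \ref{Prop:nonintegrable}. So $c(\mu)=1$, and $\Delta_j\notin\mm^{j+1}$ for some $j$. We show that a center error $e^{-t}$ can be reduced to $e^{-2t}$ in time $O(t)$. This is faster than any subexponential loss of hyperbolicity.

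\subsection{Random chains}

The letters $A,A_0,A_1$ denote constants that depend only on $X$, $\mu$ and $j$. The integer $\tau$ is large. We put
$$t=A_1\tau,\qquad r=e^{-\tau/2},\qquad i_0=\lceil3\tau/\lambda\rceil,\qquad N=\lceil10A_1/\lambda\rceil\tau ,$$
where $A_1$ is large compared with $A$ and $A_0$. The other choices are made in this order.
\begin{itemize}
\item[--] Take $k\ge\max(j,60A_1)$, so that $r^{k+1}\le e^{-30t}$. Take $\chi\in(j\Lambda_j,j\Lambda_j+1)$ as in Lemma \ref{Lem:doubling}.
\item[--] Take $\gamma\in(0,\chi)$ such that, on regular sets, lifted cylinders and the sets $\cB_i$ of large depth $i$ have diameter at most $e^{-\gamma i}$. Put $\eta_1=\gamma/8\chi$ and $\eta=\eta_1^2$. Proposition \ref{Prop:decay} gives the partitions and $\delta$.
\item[--] Take a large integer $m$, then charts of order $k$ with $\epsilon$ small, and then a regular set $\Gamma$.
\end{itemize}
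The letter $R$ stands for any quantity $e^{C\epsilon t}$ with $C$ independent of $\epsilon$ and $\tau$. It is smaller than any fixed positive power of $e^\tau$ that occurs below.

Let $\cR$ be a finite partition with $h_\mu(f,\cR)>h-\epsilon$, such that the $\rho$-neighborhood of its boundary has measure $O(\rho)$. Let $\cP$ refine it as in (P1). Cut $M$ into cubes of size $e^{-\tau}$, placed so that the $e^{-2\tau}$-neighborhood of their boundaries has measure $O(e^{-\tau})$. The common refinement $\cC$ of the cubes and $\cR^{i_0}$ is the partition into {\it cells}. At most $e^{A\tau}$ cells meet $\Gamma$.

Let $\Gamma_\tau$ be the set of $y\in\Gamma$ whose cell has measure at least $e^{-(A+1)\tau}$ and contains both cylinders of depth $2i_0$ through $y$. Then $\mu(\Gamma\setminus\Gamma_\tau)=O(e^{-\tau})$.

Given $x$, call times $0=n_0<n_1<\dots<n_{m+1}=(2m+2)N$ {\it admissible} if
$$n_l\in[(2l-1)N,2lN]\quad\text{and}\quad x_l:=f^{n_l}x\in\Gamma_\tau\qquad(1\le l\le m).$$
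Put $N_l=n_{l+1}-n_l$. A {\it chain} is a sequence $y_0=x,\,y_1,\dots,y_{m-1},\,y_m=x_m$ such that $y_l^+:=f^{N_l}y_l$ and $y_{l+1}$ lie in $\Gamma_\tau$ and in the same cell, for $0\le l<m$. Draw $y_1,\dots,y_{m-1}$ successively, each $y_{l+1}$ from $\mu$ conditioned on $\cC(y_l^+)$, and discard the sequences that are not chains. This defines a measure $\PP$ on chains, of mass at most one.

For $y,y'\in\Gamma$ in one cell, consider the point with $s=0$ and $c=z$ in the chart of $y$, and with $u=0$ in the chart of $y'$. Let $H_{y,y'}(z)$ be its $c$-coordinate in the chart of $y'$. The {\it center map} of a chain is
$$\Pi=H_{y_{m-1}^+,y_m}\circ g^{N_{m-1}}_{y_{m-1}}\circ\dots\circ g^{N_1}_{y_1}\circ H_{x_1,y_1}.$$
This map and its partial compositions are holomorphic on $|z|\le r$, where
\begin{equation}\label{eq:center}
|\Pi(0)|\le Re^{-\tau},\qquad R^{-1}\le|\Pi'|\le R .
\end{equation}

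By Lemma \ref{Lem:orbits}, along a true orbit that stays $Re^{-\tau}$-close to the chain, the center coordinates at times $n_1$ and $n_m$ are related by $\Pi$ up to $e^{-9t}$. The first block is used here only to ensure that $|s|\le Re^{-10t}$ at time $n_1$.

\subsection{The distribution of the center map}

\begin{lemma}\label{Lem:fourier}
If $m$ is large, then for $|z|\le e^{-\tau}$ and $e^{A_0\tau}\le|\zeta_0|\le e^{3t}$,
$$\Big|\int\ee(\zeta_0\Pi(z))\,d\PP\Big|\le e^{-4t}.$$
\end{lemma}

\begin{proof}
Write $|\zeta_0|=e^s$. Let $\|\cdot\|_\rho$ be the norm of $L^2(\mu\times dz)$ on $\Gamma_\tau\times[-\rho,\rho]$, and put
$$T\psi(y,z)=\frac1{\mu(\cC(y))}\int_{\cC(y)\cap\Gamma_\tau}\psi(y',H_{y,y'}(z))\,d\mu(y').$$

\begin{claim*}
There is $\delta_1>0$, independent of $m$ and $\epsilon$, with the following property. Suppose that each $\psi(y',\cdot)$ is an average of functions $\ee(\zeta_0\Pi')$, with total weight at most one and with $\Pi'$ as in \eqref{eq:center}. Then for $e^{-\tau}\le\rho\le Re^{-\tau}$,
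$$\|T\psi\|_\rho\le e^{-\delta_1t}\|\psi\|_{C\rho}+e^{-20t}.$$
\end{claim*}

Let us first conclude. Let $\psi_l(y,z)$ be the integral of $\ee(\zeta_0\Pi_l(z))$ over the continuations of $y_l=y$, where $\Pi_l$ is the part of $\Pi$ that starts with $g^{N_l}_{y_l}$. Where it is not zero, $\psi_l(y,z)=T\psi_{l+1}(f^{N_l}y,g_y^{N_l}z)$, and this substitution changes norms by at most $R$.

If $(m-2)\delta_1\ge20$, the claim gives $\|\psi_1\|_{Ce^{-\tau}}\le e^{-19t}$. Conditioning on $\cC(x_1)$ costs $e^{A\tau}$. So the integral in the lemma has $L^2$ norm at most $e^{-18t}$ in $z$. It is $e^{4t}$-Lipschitz, so its supremum is at most $e^{-4t}$.

\begin{proof}[Proof of the claim]
Put $\sigma=e^{-(1-\eta_1)s}$, $i_1=\lceil s/2\chi\rceil$ and $i_2=\lceil2s/\gamma\rceil$. We take $A_0\ge 2$ so large that $i_1\ge2i_0$. Pair $T\psi$ with a function $\varphi$. A cell contains the cylinders of depth $i_1$ of its points in $\Gamma_\tau$. So, by the Cauchy--Schwarz inequality, it is enough to estimate
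\begin{equation}\label{eq:form}
\iiint\varphi(y,z)\,\psi(y',H_{y,y'}(z))
\end{equation}
over the product of a stable and an unstable cylinder of depth $i_1$, with $y,y'\in\Gamma_\tau$.

{\it Step 1: analytic form.} Use the coordinates $(u_p,c_p,s_p)$ attached to a point of $\Gamma$ in the cell. Let $H_{pq}(z)$ be the value of $c_q$ at the point where $s_p=u_q=0$ and $c_p=z$. This is analytic in $(p,q,z)$, and $H_{pq}(0)=\Delta_k(p,q)$.

By (C3), the coordinates $(u_{\hat y},c_{\hat y},s_{\hat y})$ differ from those of the chart at $y$ by a map that is resonant up to order $k$. Hence $H_{y,y'}=\kappa_{y'}^{-1}\circ H_{\hat y\hat y'}\circ\kappa_y+O(r^{k+1})$, with local diffeomorphisms $\kappa_y$ of bounded distortion. We absorb these in $\varphi$ and $\psi$. The error is negligible, since $|\partial_z\psi|\le Re^{3t}$.

Let $I,J$ be cylinders of depth $i\in[i_1,i_2]$, with marked points $p_I,q_J$ over $\Gamma_\tau$. Put
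$$v=H_{pq_J}(z),\qquad E_{pq}(v)=H_{p_Iq_J}H_{p_Iq}^{-1}H_{pq}H_{pq_J}^{-1}(v)-v .$$
After a change of variable in $\varphi$ that depends only on $y$, and one in $\psi$ that depends only on $y'$, the integrand of \eqref{eq:form} on $I\times J$ becomes $\varphi(y,v)\,\psi(y',v+E_{\hat y\hat y'}(v))$.

The function $E$ vanishes for $p=p_I$ and for $q=q_J$. So $E$ and $\partial_vE$ are $O(e^{-\gamma i})$, even on the parents $I^+\times J^+$ of depth $i-1$. When $p_I=q_J=\hat x$ and $v=0$, the leading form of $E$ is that of $\Delta_k$. So Lemma \ref{Lem:lower} applies to $E$, with parameter $(p_I,q_J,v)$.

{\it Step 2: stopping where $E$ has size $\sigma$.} Let $S(v)$ and $S^*(v)$ be the suprema of $|E_{pq}(v)|$ over $I\times J$ and over $I^+\times J^+$. Let $\vartheta$ be a Lipschitz cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Regard $\vartheta_i=\vartheta(S(v)/\sigma)$ as a function of $(p,q,z)$. Then $\vartheta_{i_2}=1$, and we insert in \eqref{eq:form} the identity
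$$1=\vartheta_{i_1}+\sum_{i_1<i\le i_2}(\vartheta_i-\vartheta_{i-1}).$$

Let $v^+$, $E^+$ and $S^+$ be the objects attached to $(I^+,J^+)$. Then $v^+=B(v+E_{pq_{J^+}}(v))$, where $B=H_{p_Iq_{J^+}}H_{p_Iq_J}^{-1}$. Under $B$, each map ${\rm id}+E^+_{pq}$ is conjugate to a product of four maps $({\rm id}+E)^{\pm1}$, and conversely. So $S^+(v^+)$, $S^+(Bv)$ and $S^*(v)$ are comparable, and the first two differ by $O(e^{-\gamma i}S^*(v))$.

It follows that $\vartheta_i-\vartheta_{i-1}=\omega(v)+O(e^{-\gamma i})$ on $I\times J$, where $\omega(v)=\vartheta(S(v)/\sigma)-\vartheta(S^+(Bv)/\sigma)$. The error term is acceptable by the Cauchy--Schwarz inequality. Where $\omega(v)\ne0$, we have $S(v)\le C\sigma$ and $S^*(v)\ge\sigma/C$. For $i=i_1$ we put $\omega=\vartheta(S/\sigma)$.

Let $\omega(v)\ne0$, and let $y\in I$ and $y'\in J$ be points of $\Gamma$. We assert that
\begin{equation}\label{eq:W}
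W_{y,y'}\big(E(v);\lfloor(1+\eta)i\rfloor,\lfloor(1+\eta)i\rfloor\big)\ge\sigma e^{-\eta_1s/2}.
\end{equation}
For $i=i_1$ this follows from the first bound of Lemma \ref{Lem:lower}. For $i>i_1$, the parents lie in $\cB^s_{i'}(y)$ and $\cB^u_{i'}(y')$ with $i'=\lfloor(1-\epsilon)i\rfloor$, because the orbits visit the set $G$ of Section \ref{Sec:oscillatory} between the depths $i'$ and $i-1$. So $W_{y,y'}(E(v);i',i')\ge S^*(v)/4$. The second bound of Lemma \ref{Lem:lower} gives \eqref{eq:W}, since $\chi\eta i\le\eta_1s/4+O(1)$.

{\it Step 3: Fourier analysis on short intervals.} Cut the $v$-axis into intervals of length $\sigma$. Consider one that contains a point $v_0$ with $\omega(v_0)\ne0$. Only the values of $\psi$ within $C\sigma$ of $v_0$ matter, so we multiply $\psi$ by a smooth bump function at this scale.

We have $\sigma e^s=e^{\eta_1s}$ and $\sigma\le r$. Repeated integration by parts therefore shows that the product has its frequencies $\zeta$ in the range $e^s/R\le|\zeta|\le Re^s$, up to an error smaller than any power of $e^{-t}$.

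Replace $E(v)$ by $E(v_0)$. This moves the argument of $\psi$ by $O(\sigma e^{-\gamma i})$. By Bernstein's inequality, the relative error in $L^2$ is at most $Re^s\sigma e^{-\gamma i}\le Re^{-3\eta_1s}$.

The resulting operator commutes with translations in $v$. By Plancherel's theorem, its norm is bounded by the norms of the kernels $\ee(\zeta E_{\hat y\hat y'}(v_0))$, for $\zeta$ in the range above. The mixed part of this phase is at most $Re^s\le e^{5\chi i}$, and \eqref{eq:W} gives the other hypothesis of Proposition \ref{Prop:decay}. So the norm is at most $e^{-\delta i}$.

The enlarged intervals have bounded overlap. Sum over them and over $(I,J)$ by the Cauchy--Schwarz inequality, and then over the $O(t)$ values of $i$. Since $i\ge s/2\chi$ and $s\ge A_0t/A_1$, the claim follows.
\end{proof}
This completes the proof of the lemma.
\end{proof}

So the law of $\Pi(z)$ is smooth at small scales. The next lemma shows that it charges the target.

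\begin{lemma}\label{Lem:mass}
For $x$ outside a set of measure exponentially small in $\tau$, and for all admissible times,
$$\PP\{|\Pi(0)|\le Re^{-t}\}\ge e^{-t-A\tau}.$$
\end{lemma}

\begin{proof}
There are polynomially many choices of times, so we may fix one. For $1\le l<m$, define the {\it label} of $y\in\Gamma_\tau\cap f^{-N_l}\Gamma_\tau$ as the triple
$$\cC(y),\qquad\cP^{N_l+i_0}(y),\qquad\cC(f^{N_l}y).$$
By (P1), (C2) and Lemma \ref{Lem:orbits}, two points with the same label stay $Re^{-\tau}$-close for the time $N_l$.

A cell carries at most $Re^{N_lh}$ labels. Indeed, its $\cR$-word has measure at most $Re^{-i_0h}$, each of the $\cP$-words has measure at least $R^{-1}e^{-(N_l+i_0)h}$, and the first two entries of a label leave at most $R$ choices for the third. So, apart from a set of exponentially small measure, labels have conditional measure at least $R^{-1}e^{-N_lh}$ in their cell. Call these labels {\it frequent}.

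Let $\Omega$ be the set of points $y$ such that $f^{n_l-n_1}y$ has a frequent label for each $1\le l<m$. Write $y^*=f^{n_m-n_1}y$. Partition $\Omega$ according to the cell of $y^*$ and the word $\cP^{2N+i_0}(y^*)$. In each part fix one of the points $y^*$, and subdivide the part according to the $c$-coordinate in the chart of that point, to precision $e^{-t}$.

There are at most $e^{2Nh+t+A\tau}$ parts. So, for $x$ outside an exponentially small set, $x_1$ lies in $\Omega$, and its part $\Omega'$ has conditional measure at least $e^{-2Nh-t-A\tau}$ in $\xi^u_{2i_0}(x_1)$.

Points of $\Omega'$ with the same labels have the same $\cP$-word of length $n_m-n_1+2N$. By (P2), such a word has conditional measure at most $e^{-(n_m-n_1+2N)h+A\tau}$ in this cylinder. Hence the points $y\in\Omega'\cap\xi^u_{2i_0}(x_1)$ have at least $e^{(n_m-n_1)h-t-A\tau}$ different sequences of labels. The chains with a given one of these sequences have $\PP$-measure at least $R^{-1}e^{-(n_m-n_1)h}$.

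It remains to show that $|\Pi(0)|\le Re^{-t}$ for such a chain. The orbit of $y$ follows it from time $n_1$ on. Since $y\in W^u_{\rm loc}(x_1)$, the coordinates $c$ and $s$ of $y$ in the chart of $x_1$ are $O(r^{k+1})$.

By the definition of the parts and Lemma \ref{Lem:orbits}, the points $f^Ny^*$ and $f^Nx_m$ are $Re^{-t}$-close modulo the flow. Apply that lemma again, in the charts of $x_m$. It shows that the $c$-coordinate of $y^*$ there is at most $Re^{-t}$. This coordinate equals $\Pi(0)$ up to $Re^{-9t}$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:nonintegrable}}

A {\it $u$-disc at $x$} is the graph of a $1$-Lipschitz map from $\{|u|\le1\}$ to the variables $(c,s)$ of the chart. Its {\it height} is the norm of its point with $u=0$.

The image of a $u$-disc of small height under a chart map contains a $u$-disc, and the height grows by a factor at most $e^{C\epsilon}$. The image still contains a $u$-disc after a change of charts between two nearby points of $\Gamma$, and then the height is multiplied by a constant and increased by a multiple of their distance. So $u$-discs can be carried along chains.

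\begin{lemma}\label{Lem:control}
Let $L=(2m+2)N/\tau$. For almost every $x$, all large $\tau$ and all $0\le n\le L\tau$, every $u$-disc at $f^nx$ of height at most $e^{-t}$ is carried along some chain to a $u$-disc at $f^{n+L\tau}x$ of height at most $e^{-2t}$.
\end{lemma}

\begin{proof}
By the ergodic theorem and the Borel--Cantelli lemma, for large $\tau$ each of the points $f^nx$ has admissible times and satisfies Lemma \ref{Lem:mass}. Rename this point $x$. Let $c_*$ be the center coordinate of the disc at $u=0$, and let $z=g_x^{N_0}(c_*)$. Then $|z|\le Re^{-t}$.

Let $\rho$ be the law of $\Pi(z)$ under $\PP$, convolved with a smooth probability density supported in $[-e^{-5t/2},e^{-5t/2}]$. By Lemma \ref{Lem:fourier} and Fourier inversion, $\rho$ differs by $O(e^{-t})$ from a function whose derivative is at most $e^{2A_0\tau}$.

By Lemma \ref{Lem:mass} and \eqref{eq:center}, $\rho\ge R^{-1}e^{-A\tau}$ at some point of $[-Re^{-t},Re^{-t}]$. Since $A_1$ is large compared with $A$ and $A_0$, it follows that $\rho(0)>0$. So some chain has $|\Pi(z)|\le e^{-5t/2}$.

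Carry the disc along this chain. The backward orbit of the final point with $u=0$ stays $Re^{-\tau}$-close to the chain. By Lemma \ref{Lem:orbits} it starts with $|u|\le Re^{-10t}$, hence with center coordinate $c_*+O(Re^{-10t})$. So it ends with $|c|\le Re^{-5t/2}$ and $|s|\le e^{-9t}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:nonintegrable}]
Fix $a\in(0,h)$ and $\varepsilon<h-a$, and take $\cQ,\delta_0,T_n$ from Lemma \ref{Lem:shadow}. The constant $L$ does not depend on $\epsilon$, so we may take $\epsilon$ much smaller than $\delta_0/L$. Choose a large $\tau_0$ and a set $B\subset\Gamma$ of positive measure on which Lemma \ref{Lem:control} holds for all $\tau\ge\tau_0$. Shrink $B$ so that its diameter is much smaller than $e^{-A_1\tau_0}$.

There are arbitrarily large $n$ with $\mu(B\cap f^{-n}B)\ge\mu(B)^2/2$. By the Shannon--McMillan--Breiman theorem, $B\cap f^{-n}B\cap T_n$ then contains a set $\Sigma$ of $\lfloor e^{na}\rfloor$ points with distinct words in $\cQ^n$.

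Let $x,x'\in\Sigma$, and take a $u$-disc at $x$ of height at most $e^{-A_1\tau_0}$. Apply Lemma \ref{Lem:control} with $\tau=\tau_0,2\tau_0,4\tau_0,\dots$, as long as the total time does not exceed $\delta_0n$. The height is then at most $e^{-\delta_0n/2L}$. Follow the orbit of $x$ until time $n$. The height grows by at most $e^{C\epsilon n}$, so it stays exponentially small. Changing to the chart of $x'$, we obtain a $u$-disc at $x'$ of height at most $e^{-A_1\tau_0}$.

This can be repeated along any sequence $(x_i)$ in $\Sigma$. The nested pieces of the first disc have a common point $z_0$. The $u$-coordinate contracts in the past. So the chart coordinates of this orbit are $O(e^{-\tau/2})$ during the stage with parameter $\tau$, and afterwards they are exponentially small except near the end of the block. Their sum over a block tends to zero as $\tau_0$ and $n$ grow. By (C1) and (C2), the conditions \eqref{eq:shadow} hold.

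Only charts with bounded $K$ are used. So the invariant cones show that, along these orbits, the linear Poincar\'e flow at time $T$ has $\dim E^u$ singular values at least $C^{-1}e^{\lambda T/2}$ and $\dim E^s$ singular values at most $Ce^{-\lambda T/2}$.

The closure of the set of all resulting sequences $(x_i,z_i,t_i)$ and their shifts is compact and shift invariant. It keeps these bounds and \eqref{eq:shadow}, and it projects onto the full shift on $\Sigma$. Lift the uniform Bernoulli measure to an ergodic measure on it. For this process $h^*=\log\#\Sigma$. Lemma \ref{Lem:shadow} gives an ergodic $\nu\in\cU$ with $|h_\nu(X)-a|<2\varepsilon$, and $\nu$ has the required numbers of positive and negative exponents. So $\mu$ is flexible.
\end{proof}

\end{document}
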